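# A Finite-Sample Wilks Theorem for Portfolios of E-Values and Its Sequential Hypothesis Tests

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the largest log-wealth $K_n$ that a constant portfolio of $d$ e-values earns in hindsight on $n$ independent observations. In dual form, this is the empirical likelihood ratio statistic and the KL-inf statistic of the bandit literature. It is usually calibrated by subtracting the regret of a universal portfolio, which is of order $d\log n$. We show that the $\log n$ is unnecessary. Under the null, $\mathbb E e^{tK_n}\le(1-t)^{-d}$ for every $n$ and every $t\in[0,1)$, so the moment generating function of $2K_n$ is at most that of $\chi^2_{2d}$. This holds for every $d$-dimensional convex family of e-values, with no further moment or regularity conditions. From it we build an e-process whose regret depends on $n$ only through $K_n$ and an additive term $(1+o(1))\log\log n$, and we prove that no test supermartingale can do the same when $d\ge2$. The consequences include nonasymptotic bounds on expected rejection times, iterated-logarithm stopping thresholds for nonparametric bandits, and the exact minimax rate of maximum likelihood for Gaussian mixtures with sub-Gaussian mixing distributions.

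## 1 Introduction

Let $\mathbf E_1,\mathbf E_2,\dots$ be i.i.d. random vectors $\mathbf E_i=(1,E_i^{(1)},\dots,E_i^{(d)})$ with nonnegative entries, and consider the null hypothesis
$$\mathcal P:=\{P:\ \mathbb E_P[E_1^{(j)}]\le1\text{ for }j=1,\dots,d\}.$$
A gambler who rebalances to a fixed portfolio $\lambda$ in the simplex $\triangle_d$ has wealth $\prod_{i\le n}\lambda^\top\mathbf E_i$. The best log-wealth in hindsight is
$$K_n:=\max_{\lambda\in\triangle_d}\sum_{i=1}^n\log(\lambda^\top\mathbf E_i).\tag{1}$$
By convex duality, $K_n=n\inf_{P\in\mathcal P}\mathrm{KL}(\widehat P_n\|P)$, where $\widehat P_n$ is the empirical distribution. Thus $K_n$ is the nonparametric log-likelihood ratio statistic for $\mathcal P$.

Waudby-Smith, Sandoval and Jordan (2025) proved that an e-process is asymptotically optimal against every alternative, in growth rate and in expected rejection time, if its logarithm stays within $o(n)$ of $K_n$. Their examples come from the universal portfolio (Cover, 1991; Cover and Ordentlich, 1996). One of them is
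$$W_n^{\mathrm{CO}}:=\exp\{K_n-\tfrac d2\log(n+1)-\log2\}.\tag{2}$$

Their optimality is in the limit where the level $\alpha$ tends to zero with everything else fixed. At conventional levels, the penalty $\frac d2\log n$ is usually much larger than $\log(1/\alpha)$. Classical asymptotics suggest that this penalty is wasteful, since $2K_n$ has a limit of chi-squared type under regularity conditions (Wilks, 1938; Owen, 1990). However, that limit is not uniform over $\mathcal P$, and it gives no valid test at any sample size.

Our main question is whether the Wilks phenomenon holds in finite samples, uniformly over the whole null. It does, once the degrees of freedom are doubled.

> **Theorem (informal summary of Sections 2–4).** Consider any $d$-dimensional convex family of e-values.
>
> (i) For independent observations, every $n$ and every $t\in[0,1)$, under the null,
> $$\mathbb E e^{tK_n}\le(1-t)^{-d},\qquad\text{so that}\qquad \mathbb P\big(K_n\ge d+\sqrt{2dx}+x\big)\le e^{-x}.$$
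>
> (ii) For i.i.d. observations, there is an explicit e-process $W$ with
> $$\log W_n\ge K_n-O\big(d\log(2+K_n/d)\big)-(1+o(1))\log\log n.$$
>
> (iii) For $d\ge2$ and large $n$, a test $\mathcal P$-supermartingale must give up order $d\log n$ even to compete with $K_n/2$.
>
> (iv) For e-values bounded by a constant, the test based on $W$ satisfies
> $$\mathbb E_Q[\tau_\alpha]\lesssim\frac{\log(1/\alpha)+d+\log\log(3+1/\ell_Q^\star)}{\ell_Q^\star}$$
> at every level and every alternative $Q$, where $\ell_Q^\star$ is the optimal growth rate.

Explicit bounds free of $n$ were known in two special cases. R. Agrawal (2020) proved (i) for multinomial data. For a single e-value per observation, Ming, Shen and Wang (2026) proved $\mathbb P(K_n\ge x)\le e^{-x}$, settling a conjecture of Wang and Zhao (2003). The first proof reduces to binomial counts, and the second uses the order of the real line. For general families with $d\ge2$, the distribution-free calibrations known to us pay a multiple of $d\log n$. Part (iii) shows that regret bounds for betting strategies cannot remove this cost.

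### 1.1 Preliminaries: notation and background

**(i) Concave families.** We work in a setting more general than (1). Throughout, $d\ge1$ and $[n]:=\{1,\dots,n\}$.

**Definition 1.1.** A *concave e-family of dimension $d$* consists of a nonempty convex set $\Lambda$ of affine dimension at most $d$ and independent random concave functions $Z_1,Z_2,\dots:\Lambda\to[0,\infty)$ such that $\mathbb E Z_i(\lambda)\le1$ for all $i$ and $\lambda$. We write
$$K_n:=\sup_{\lambda\in\Lambda}\sum_{i=1}^n\log Z_i(\lambda).$$

The set $\Lambda$ may be unbounded, and the $Z_i$ need not be identically distributed. The *portfolio setting* is the case $Z_i(\lambda)=\lambda^\top\mathbf E_i$ on $\triangle_d$.

**(ii) E-processes.** A *test supermartingale* is a nonnegative supermartingale started at one. A *test $\mathcal P$-supermartingale* has this property under every $P\in\mathcal P$, in the filtration of the data. An *e-process* $W$ is a nonnegative adapted process that is dominated under each null by a test supermartingale, which may depend on that null. The rejection time $\tau_\alpha:=\inf\{n:W_n\ge1/\alpha\}$ is then finite with null probability at most $\alpha$.

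**(iii) Log-optimal portfolios.** In the portfolio setting, let $\lambda_Q$ maximize $\mathbb E_Q\log(\lambda^\top\mathbf E_1)$, and let $\ell_Q^\star$ be the maximum. When $\ell_Q^\star<\infty$, the numeraire property holds (Cover and Thomas, 2006, Chapter 16):
$$\mathbb E_Q\big[\lambda^\top\mathbf E_1/\lambda_Q^\top\mathbf E_1\big]\le1\quad\text{for all }\lambda\in\triangle_d.\tag{3}$$
Waudby-Smith et al. (2025) show that no e-process grows at an almost sure rate above $\ell_Q^\star$. They also show that every level-$\alpha$ stopping rule has $Q$-expectation at least $\log(1/\alpha)/\ell_Q^\star$.

**(iv) Three functions.** For $x\ge d$, $\nu\ge1$ and $\varepsilon\in(0,1)$, define
$$\begin{aligned}
\psi_d(x)&:=x-d-d\log(x/d),\\
w(\nu)&:=(e+\log\nu)\log^2(e+\log\nu),\\
c_d(\varepsilon)&:=(d+3)\log(1/\varepsilon)+2\log d+6.
\end{aligned}$$
The function $\psi_d$ is increasing and $1$-Lipschitz, and $\log w(n)\sim\log\log n$.

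### 1.2 A concrete problem to keep in mind: the mean of a bounded vector

Let $X_1,X_2,\dots$ be i.i.d. in a known compact set $\mathcal X\subset\mathbb R^d$. To test whether their mean is $\mu$, take
$$Z_i(\lambda)=1+\lambda^\top(X_i-\mu),\qquad\Lambda=\{\lambda:1+\lambda^\top(x-\mu)\ge0\text{ for all }x\in\mathcal X\}.$$
Then $K_n$ is Owen's empirical log-likelihood ratio statistic whenever his Lagrange multiplier lies in $\Lambda$.

Take $d=10$, $n=10^6$ and $\alpha=0.05$. The asymptotic critical value for $K_n$ is $9.2$, while a penalty of the size in (2) gives $72.8$. Our results give $19.9$ for a fixed sample size, and $45$ if the test is monitored at all sample sizes.

## 2 A finite-sample Wilks theorem

**Theorem 2.1 (Finite-sample Wilks theorem).** For every concave e-family of dimension $d$, every $n\ge1$ and every $t\in[0,1)$,
$$\mathbb E\Big[\sup_{\lambda\in\Lambda}\prod_{i=1}^n\Big(1-t+t\sqrt{Z_i(\lambda)}\Big)^2\Big]\le(1-t)^{-d}.\tag{4}$$
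Consequently,
$$\mathbb E e^{tK_n}\le(1-t)^{-d},\qquad \mathbb P(K_n\ge x)\le e^{-\psi_d(x)}=\Big(\frac{ex}{d}\Big)^de^{-x}\quad(x\ge d).\tag{5}$$
Moreover,
$$\mathbb E\Big[\sup_{\lambda\in\Lambda}\Big(\frac1n\sum_{i=1}^n\sqrt{Z_i(\lambda)}\Big)^2\Big]\le1+\frac dn.\tag{6}$$

The tail bound in the introduction follows from $\psi_d(d+\sqrt{2dx}+x)\ge x$. This is the inequality $1+r+r^2/2\le e^r$ at $r=\sqrt{2x/d}$.

### 2.1 The proof, via a random training sample

We give the proof here because it is the main idea of the paper. We train a universal portfolio on a random subset of the observations and bet only on the others. Averaging over the subset gives an e-value, and this e-value dominates the supremum in (4) on every sample path, up to the factor $(1-t)^{-d}$.

Suppose for the moment that $\Lambda$ is compact and that the $Z_i$ are continuous. For $S\subseteq[n]$, put
$$Z_S(\lambda):=\prod_{i\in S}Z_i(\lambda),\qquad I_S:=\int_\Lambda Z_S(\lambda)\,d\lambda,\qquad I:=I_{[n]},\qquad p_S:=(1-t)^{|S|}t^{n-|S|}.$$
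Here $d\lambda$ is Lebesgue measure on the affine hull of $\Lambda$, or a unit mass if $\Lambda$ is a point. The weights $p_S$ sum to one.

**Lemma 2.2.** For any nonnegative continuous concave functions $Z_1,\dots,Z_n$ on a compact convex set $\Lambda$ of dimension at most $d$, and any $u\in\Lambda$,
$$\sum_{S\subseteq[n]}p_S\,I_S\,Z_{S^c}(u)\le(1-t)^{-d}I,\tag{7}$$
$$\sum_{i=1}^nI_{[n]\setminus\{i\}}\,Z_i(u)\le(n+d)I.\tag{8}$$

*Proof.* By concavity, and then by expanding the product,
$$Z_{[n]}\big((1-t)\lambda+tu\big)\ge\prod_{i=1}^n\big((1-t)Z_i(\lambda)+tZ_i(u)\big)=\sum_Sp_SZ_S(\lambda)Z_{S^c}(u).$$
Integrate over $\lambda$. The map $\lambda\mapsto(1-t)\lambda+tu$ sends $\Lambda$ into itself and has Jacobian at least $(1-t)^d$. So the left side integrates to at most $(1-t)^{-d}I$, which proves (7).

Both sides of (7) equal $I$ at $t=0$. Comparing their right derivatives there gives (8). ∎

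*Proof of Theorem 2.1.* We first reduce to positive continuous functions on a compact set. The $Z_i$ are continuous on the relative interior of $\Lambda$, and $Z_i((1-\delta)u+\delta\lambda)\ge(1-\delta)Z_i(u)$. So each supremum in the theorem is unchanged when restricted to a countable dense subset of the relative interior. In particular, it is measurable.

We exhaust the relative interior by compact convex sets. By monotone convergence, we may assume that $\Lambda$ is compact and the $Z_i$ are continuous. Replacing $Z_i$ by $(1-\delta)Z_i+\delta$ preserves the hypotheses and multiplies the left sides of (4) and (6) by at least $(1-\delta)^n$. Letting $\delta\to0$ at the end, we may also assume $Z_i>0$.

By independence and Tonelli's theorem, for each $S$,
$$\mathbb E\Big[\frac I{I_S}\,\Big|\,(Z_i)_{i\in S}\Big]=\frac1{I_S}\int_\Lambda Z_S(\lambda)\prod_{i\notin S}\mathbb EZ_i(\lambda)\,d\lambda\le1.\tag{9}$$
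For every $u\in\Lambda$, the Cauchy–Schwarz inequality and (7) give
$$\begin{aligned}
\prod_{i=1}^n\Big(1-t+t\sqrt{Z_i(u)}\Big)^2
&=\Big(\sum_Sp_S\sqrt{Z_{S^c}(u)}\Big)^2\\
&\le\Big(\sum_Sp_S\frac{I_SZ_{S^c}(u)}I\Big)\Big(\sum_Sp_S\frac I{I_S}\Big)\\
&\le(1-t)^{-d}\sum_Sp_S\frac I{I_S}.
\end{aligned}$$
The last sum does not involve $u$, and its mean is at most one by (9). This proves (4).

The arithmetic–geometric mean inequality gives $(1-t+t\sqrt z)^2\ge z^t$, and hence the first part of (5). The second part is Markov's inequality with $t=1-d/x$.

Finally, Cauchy–Schwarz and (8) give
$$\Big(\sum_i\sqrt{Z_i(u)}\Big)^2\le(n+d)\sum_i\frac I{I_{[n]\setminus\{i\}}}.$$
The right side has mean at most $n(n+d)$ by (9), which proves (6). ∎

### 2.2 Sharpness

**Proposition 2.3.** For each $d\ge1$:

(i) Equality holds in (6) for every $n$ and every multinomial distribution with $d+1$ cells of positive probability.

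(ii) The exponent $d$ in (4) cannot be replaced by any smaller number.

(iii) The exponent $d$ in the first part of (5) cannot be replaced by any number below $d\log2$.

The proof is in Appendix A.1. By (i), inequality (6) extends to all concave e-families the fact that Pearson's statistic has mean $d$. By (iii), some inflation of the asymptotic degrees of freedom is necessary. The theorem uses $2d$, and no universal bound of this form can use fewer than $1.38d$.

## 3 E-processes with iterated-logarithm regret

Define
$$W_n:=\frac{1+V_n}2,\qquad V_n:=\frac{d\,e^{\psi_d(K_n)-2}}{K_n^3\,w(n)}\quad\text{if }d+1\le K_n<\infty.\tag{10}$$
Set $V_n:=0$ if $K_n<d+1$, and $V_n:=\infty$ if $K_n=\infty$. Computing $W_n$ requires the same convex program as computing (2).

**Theorem 3.1.** For every i.i.d. concave e-family of dimension $d$,
$$\mathbb E\Big[\sup_{n\ge1}W_n\Big]\le1.\tag{11}$$
In particular, $W$ is an e-process. Furthermore, for every data sequence, every $n$ and every $\varepsilon\in(0,1)$,
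$$\log W_n\ge(1-\varepsilon)K_n-c_d(\varepsilon)-\log w(n).\tag{12}$$

The proof is in Appendix A.2. When $K_n>d$, taking $\varepsilon=d/K_n$ gives the regret bound stated in the introduction.

The term $\log w(n)$ is not multiplied by $d$. Together, (11) and (12) imply that
$$\limsup_{n\to\infty}\frac{K_n}{\log\log n}\le1\quad\text{almost surely}$$
under every null and in every dimension. Fair coin tossing attains the constant $1$, by the classical law of the iterated logarithm.

The process (2) lies below the wealth of a single betting strategy. The next result shows that $W$ does not.

**Proposition 3.2 (Test supermartingales must pay $d\log n$).** Consider the portfolio setting with $d\ge2$, and fix $n\ge d^3$ and $t\in(0,1]$. Let $M$ be a test $\mathcal P$-supermartingale. Suppose that, for a constant $r$, we have $\log M_n\ge tK_n-r$ almost surely under every $P\in\mathcal P$. Then
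$$r\ge\frac t{40}\Big\lfloor\frac d2\Big\rfloor\Big\lfloor\log_4\frac n{d^3}\Big\rfloor.$$

The proof is in Appendix A.3. It constructs bounded e-values with conditional mean one for which $\mathbb EK_n$ is of order at least $d\log n$. So independence in Theorem 2.1 cannot be weakened to martingale dependence.

**Remark 3.3.** The process (2) can exceed $W_n$ when $d$ and $n$ are small, or when $K_n$ is very large. The average $(W+W^{\mathrm{CO}})/2$ is an e-process, and its logarithm is within $\log2$ of the larger of the two.

## 4 Nonasymptotic bounds on the expected rejection time

We return to the portfolio setting. For an alternative with $0<\ell_Q^\star<\infty$, define
$$\kappa_Q:=\frac{\mathbb E_Q\big[(\log^+\lambda_Q^\top\mathbf E_1)^2\big]}{\ell_Q^\star}.$$
This is the usual bound on the mean overshoot of the oracle's log-wealth.

**Theorem 4.1.** Let $W$ be the e-process (10), let $\tau_\alpha$ be its rejection time, and suppose $0<\ell_Q^\star<\infty$. Then $n^{-1}\log W_n\to\ell_Q^\star$ almost surely under $Q$. For all $\alpha\in(0,1)$ and $\varepsilon\in(0,1/2)$,
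$$\ell_Q^\star\,\mathbb E_Q[\tau_\alpha]\le\frac{\log(1/\alpha)+c_d(\varepsilon)+\log w\big(1+2/(\varepsilon\ell_Q^\star)\big)}{1-2\varepsilon}+\frac{\kappa_Q}{(1-2\varepsilon)^2}.$$
If the entries of $\mathbf E_1$ are at most $B$, then $\kappa_Q\le2+\log B$.

The proof is in Appendix A.4. The test does not depend on $\varepsilon$. It therefore attains the lower bound $\log(1/\alpha)/\ell_Q^\star$ to first order along every sequence of dimensions, alternatives and levels with
$$d+\log\log(3+1/\ell_Q^\star)+\kappa_Q=o(\log(1/\alpha)).$$
The same argument applied to (2) yields a term of order $d\log(d/\ell_Q^\star)$. Some iterated-logarithm term is unavoidable as alternatives approach the null (Farrell, 1964; Agrawal, Ram and Ramdas, 2025).

## 5 Implications for some testing and estimation problems

### 5.1 Empirical likelihood and stopping thresholds for bandits

Let $g:\mathcal X\to\mathbb R^d$ be measurable, and consider the null $\mathbb Eg(X)\le0$, read coordinatewise. Take
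$$Z_i(\lambda)=1+\lambda^\top g(X_i),\qquad \Lambda=\{\lambda\ge0:\ 1+\lambda^\top g\ge0\text{ on }\mathcal X\}.$$
For an equality constraint, drop the sign restriction on the corresponding coordinate of $\lambda$.

The statistic $K_n$ is then the dual form of $n$ times the empirical KL-inf. Bounded means have $d=1$. Means under a known bound on a higher moment have $d=2$. Theorem 2.1 gives finite-sample tests and confidence regions for all such problems, and Theorem 3.1 gives confidence sequences. The latter also extends to several data streams.

**Corollary 5.1.** Consider $A$ independent streams, each an i.i.d. concave e-family of dimension $d$. With probability at least $1-\alpha$, simultaneously for all $n_1,\dots,n_A\ge1$ and all $\varepsilon\in(0,1)$,
$$(1-\varepsilon)\sum_{a=1}^AK^{(a)}_{n_a}\le\log\frac1\alpha+\sum_{a=1}^A\log w(n_a)+A\,c_d(\varepsilon).$$

*Proof.* By independence and (11), $\prod_a\sup_nW_n^{(a)}$ has mean at most one. Apply Markov's inequality and then (12). ∎

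Since the bound holds for all sample sizes at once, it applies under any adaptive sampling rule. Kaufmann and Koolen (2021) obtained thresholds growing like $\log\log n_a$ for one-parameter exponential families. The regret-based nonparametric thresholds of Agrawal, Koolen and Juneja (2021) grow like $\log n_a$.

### 5.2 Likelihood ratios in convex models

Suppose that independent observations $X_i$ have densities $f_{i,\lambda_0}$, where $f_{i,\lambda}$ is affine in a parameter $\lambda$ ranging over a convex set of dimension $d$. Taking $Z_i(\lambda)=f_{i,\lambda}(X_i)/f_{i,\lambda_0}(X_i)$ shows that the ordinary log-likelihood ratio statistic satisfies (5).

The true parameter may lie on the boundary or be unidentified, and the Fisher information may be singular or infinite. Examples include mixtures with known components and quantum state tomography with measurements fixed in advance.

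The theorem also bounds the estimation error, with no logarithmic factor.

**Proposition 5.2.** Let $X_1,\dots,X_n$ be i.i.d. from $P$. Let $\mathcal Z$ be a convex set of measurable functions $z\ge0$ with $\mathbb E_Pz\le1$. Suppose that $\mathcal Z\cup\{1\}$ spans a space of dimension at most $d$, and put $h(z):=\mathbb E_P(\sqrt z-1)^2$. Then for all $a\ge0$ and $y>0$,
$$P\Big(\exists z\in\mathcal Z:\ \sum_{i=1}^n\log z(X_i)\ge-a\ \text{ and }\ h(z)>y\Big)\le10^d\,e^{a/4-ny/192}.$$

The proof is in Appendix A.5. If the event is not measurable, the bound holds for its outer probability. In particular, maximum likelihood has squared Hellinger risk $O(d/n)$ in every well-specified convex model of dimension $d$.

### 5.3 Gaussian location mixtures

Proposition 5.2 also applies to infinite-dimensional models with good linear approximations. Let $\varphi$ be the standard normal density on $\mathbb R^p$, and put $f_G(x):=\int\varphi(x-\theta)\,dG(\theta)$. Given $n$ i.i.d. observations from $f_G$, let $\widehat G$ maximize the likelihood over all mixing distributions.

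**Corollary 5.3.** Suppose $G(|\theta|>r)\le\Gamma e^{-r^2/\Gamma}$ for all $r>0$. There is a constant $C$, depending only on $p$ and $\Gamma$, such that for all $n\ge2$,
$$\mathbb E\int\Big(\sqrt{f_{\widehat G}}-\sqrt{f_G}\Big)^2\le C\,\frac{(\log n)^p}n.$$

The proof is in Appendix A.6. Zhang (2009), for $p=1$, and Saha and Guntuboyina (2020) obtained the rate $(\log n)^{p+1}/n$. Kim and Guntuboyina (2022) proved a minimax lower bound of order $(\log n)^p/n$ over such classes when $\Gamma$ is large enough. Corollary 5.3 closes the gap between these results.

## 6 Distribution-uniform guarantees under the alternative

By (3), the functions $\lambda\mapsto\lambda^\top\mathbf E_i/\lambda_Q^\top\mathbf E_i$ form a concave e-family under $Q$. Our results therefore also control the advantage of hindsight over the oracle,
$$\Delta_n:=K_n-\sum_{i=1}^n\log(\lambda_Q^\top\mathbf E_i)\ge0.$$
Let $\lambda_n^{\mathrm U}$ be Cover's portfolio with the uniform prior. This is the mean of the density on $\triangle_d$ proportional to $\prod_{i<n}\lambda^\top\mathbf E_i$.

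**Corollary 6.1.** For every $Q$ with $\ell_Q^\star<\infty$:

(i) $\mathbb E_Qe^{t\Delta_n}\le(1-t)^{-d}$ for all $n$ and all $t\in[0,1)$.

(ii) For all $x>0$ and $\varepsilon\in(0,1)$,
$$Q\big(\exists n:\ (1-\varepsilon)\Delta_n\ge x+c_d(\varepsilon)+\log w(n)\big)\le e^{-x}.$$

(iii) $\ell_Q^\star-\mathbb E_Q\log\big((\lambda_n^{\mathrm U})^\top\mathbf E_n\big)\le\log(1+d/n)$ for all $n$.

*Proof.* Parts (i) and (ii) are Theorems 2.1 and 3.1 applied to the family above.

For (iii), take $Z_i(\lambda)=\lambda^\top\mathbf E_i$, so that $Z_n(\lambda_n^{\mathrm U})=I/I_{[n-1]}$. Divide (8) by $I$ and take expectations. The $n$ summands have the same distribution, so
$$\mathbb E_Q\big[Z_n(\lambda_Q)/Z_n(\lambda_n^{\mathrm U})\big]\le1+d/n.$$
Jensen's inequality gives the claim. ∎

Part (iii) bounds the expected loss of each individual bet. A regret bound controls only the sum of these losses.

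## 7 Further discussion of related work

Calibration of KL-inf by regret bounds appears in Agrawal, Koolen and Juneja (2021) and Orabona and Jun (2024). Earlier deviation bounds for bounded means, such as that of Cappé et al. (2013), have a prefactor polynomial in $n$. For scalar bounded data, iterated-logarithm guarantees for mixture strategies are developed by Orabona and Jun (2024), Agrawal and Ramdas (2026) and Orabona (2026). Proposition 3.2 shows that, for $d\ge2$, no betting strategy has a pathwise guarantee of the form (12).

For multinomial data, Guo and Richardson (2021) refined the bound of R. Agrawal (2020). For a single e-value, the inequality of Ming, Shen and Wang (2026) is sharper than (5). We do not improve either special case. Other nonasymptotic forms of the Wilks phenomenon (Boucheron and Massart, 2011; Spokoiny, 2012) cover different models, under boundedness, margin or local regularity conditions.

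Several of our tools are borrowed:

- Contracting the simplex toward a comparator is the argument of Blum and Kalai (1999).
- The ratios $I/I_S$ are training-sample Bayes factors, whose averages were studied by Berger and Pericchi (1996). Their validity in (9) is the sample-splitting principle of Wasserman, Ramdas and Balakrishnan (2020).
- We pass from fixed to arbitrary sample sizes by the reverse submartingale method of Manole and Ramdas (2023).
- The adaptive construction in Proposition 3.2 is in the spirit of a lower bound of Lattimore (2023) for linear regression.
- The covering step in Proposition 5.2 follows the approach of Le Cam (1973).

The new step is to read the contraction as an average over training samples, as in (7), and to pair that average with (9).

## 8 Summary and discussion

For independent data, the maximized log-wealth of any $d$-dimensional convex family of e-values has a moment generating function no larger than that of a gamma variable with shape $d$. This gives a calibration of empirical likelihood that holds at every sample size and does not depend on the sample size. It also gives e-processes that are asymptotically instance-optimal while avoiding the $d\log n$ penalty that every test supermartingale must pay.

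Two quantitative questions remain. The best universal exponent in (5) lies between $d\log2$ and $d$, and we have not determined it. We also have not determined whether $\mathbb Ee^{tK_n}\le C^d(1-t)^{-d/2}$ holds for an absolute constant $C$, which would match the Gaussian exponent as $t\to1$.

## Appendix A. Proofs of the remaining results

### A.1 Proof of Proposition 2.3

Let the $X_i$ be i.i.d. on $\{0,\dots,d\}$ with probabilities $\pi_j>0$ and cell counts $N_j$. Put $Z_i(\lambda)=\lambda_{X_i}/\pi_{X_i}$ on $\triangle_d$. By Cauchy–Schwarz,
$$\sup_\lambda\Big(\sum_i\sqrt{Z_i(\lambda)}\Big)^2=\sum_j\frac{N_j^2}{\pi_j}=n^2+nT_n,$$
where $T_n$ is Pearson's statistic. Since $\mathbb ET_n=d$, this proves (i).

In the same example, the right derivative at $t=0$ of the left side of (4) is
$$\mathbb E\big[2n\big(\sqrt{1+T_n/n}-1\big)\big].$$
The variable inside is nonnegative and converges in law to $\chi^2_d$. By Fatou's lemma, the limit inferior of this derivative is at least $d$. Any valid exponent bounds the derivative for every $n$, which proves (ii).

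For (iii), take $n=d$, $\Lambda=[-1,1]^d$ and $Z_i(\lambda)=1+\sigma_i\lambda_i$, with independent fair signs $\sigma_i$. Then $K_n=d\log2$ surely. Let $t\to0$. ∎

### A.2 Proof of Theorem 3.1

*Step 1: a maximal inequality.* We show that for real $\nu\ge1$ and $x\ge d$,
$$\mathbb P\big(\exists n\ge\nu:\ K_n/n\ge x/\nu\big)\le e^{-\psi_d(x)}.\tag{13}$$
The case $x=d$ is trivial. Replacing $\nu$ by $\lceil\nu\rceil$ enlarges the event, so assume that $\nu$ is an integer.

Put $t=1-d/x$ and $Y_n=\exp(t\nu K_n/n)$. Let $Y_n^{-i}$ be the same statistic computed from the first $n+1$ observations with the $i$th removed. An average of $n+1$ terms is the average of its leave-one-out averages. By convexity of the supremum and of the exponential,
$$Y_{n+1}\le\frac1{n+1}\sum_{i=1}^{n+1}Y_n^{-i}=\mathbb E[Y_n\mid\mathcal G_{n+1}].$$
Here $\mathcal G_m$ is the $\sigma$-field of events invariant under permutations of the first $m$ observations.

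Thus $(Y_n)_{n\ge\nu}$ is a nonnegative reverse submartingale, and $\mathbb EY_\nu\le(1-t)^{-d}$ by (5). Doob's maximal inequality bounds the probability in (13) by $e^{-tx}(1-t)^{-d}=e^{-\psi_d(x)}$.

*Step 2: proof of (11).* For integers $k\ge d$ and $j\ge0$, let $\nu_{k,j}=(1+1/k)^j$. Let $A_{k,j}$ be the event in (13) with $x=k$ and $\nu=\nu_{k,j}$.

Almost surely, all the $K_n$ are finite. If $V_n>0$, choose $k$ and $j$ so that
$$k+1\le K_n<k+2,\qquad\nu_{k,j}\le n<\nu_{k,j+1}.$$
Then $K_n/n\ge k/\nu_{k,j}$, so $A_{k,j}$ occurs. Also $\psi_d(K_n)\le\psi_d(k)+2$. Hence
$$\sup_nV_n\le\sum_{k\ge d}\sum_{j\ge0}\frac{d\,e^{\psi_d(k)}}{(k+1)^3\,w(\nu_{k,j})}\,\mathbf 1_{A_{k,j}}.$$
We have $w(1)=e$, $\int_0^\infty dv/w(e^v)=1$ and $\log(1+1/k)\ge1/(k+\frac12)$. Therefore
$$\sum_{j\ge0}\frac1{w(\nu_{k,j})}\le\frac1e+\frac1{\log(1+1/k)}\le k+1.$$
By (13), $\mathbb E\sup_nV_n\le\sum_{k\ge d}d/(k+1)^2\le1$, which proves (11).

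Under each null, $W_n$ is dominated by the conditional expectation of $\sup_mW_m$ given the first $n$ observations. This is a nonnegative martingale with mean at most one, so $W$ is an e-process.

*Step 3: proof of (12).* If $K_n<d+1$, then $(1-\varepsilon)K_n\le(d+1)\log(1/\varepsilon)$ and $\log W_n=-\log2$, so (12) holds. If $d+1\le K_n<\infty$, then
$$\log W_n\ge K_n-(d+3)\log\frac{K_n}d-d-2\log d-2-\log2-\log w(n).$$
Apply $\log y\le\eta y+\log(1/\eta)-1$ with $y=K_n/d$ and $\eta=\varepsilon d/(d+3)$. This gives
$$(d+3)\log\frac{K_n}d\le\varepsilon K_n+(d+3)\log\frac1\varepsilon+(d+3)\log\Big(1+\frac3d\Big)-d-3.$$
The quantity $(d+3)\log(1+3/d)$ decreases in $d$, so it is at most $4\log4$. Since $4\log4-1+\log2<6$, inequality (12) follows. ∎

### A.3 Proof of Proposition 3.2

Write $\mathbf E_i=(1,\mathbf 1+X_i)$, and restrict attention to $X_i\in[-1,1]^d$. Regard $M_k$ as a function of the first $k$ observations.

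*Step 1: reduction to adaptive data.* Any finite sequence $x=(x_1,\dots,x_k)$ has positive probability under the null $P_x$ that is uniform on $\{\pm x_1,\dots,\pm x_k\}$. So $\log M_n\ge tK_n-r$ holds on every sequence.

For $v\in[-1,1]^d$, apply the supermartingale property at the history $x$ under the null $\delta P_x+(1-\delta)\,\mathrm{Unif}\{\pm v\}$. Using $M\ge0$ and letting $\delta\to0$, we get
$$\tfrac12M_{k+1}(x,v)+\tfrac12M_{k+1}(x,-v)\le M_k(x).$$
For the empty history this holds directly.

Hence $\mathbb EM_n\le1$ whenever each $X_i$ is a predictable vector multiplied by a fresh fair sign. Jensen's inequality then gives $r\ge t\,\mathbb EK_n$. It remains to construct such data with $\mathbb EK_n$ large.

*Step 2: two coordinates.* Let $J=\lfloor\log_4(n/d^3)\rfloor$, $n_j=d^24^j$ and $\delta_j=1/(8\sqrt{n_j})$. We generate observations supported on a fixed pair of coordinates. Alongside them we define weights $\gamma_j\in\mathbb R^2$ for the corresponding two e-values, starting from $\gamma_0=(\frac1{4d},\frac1{4d})$.

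At stage $j=1,\dots,J$, choose a unit vector $v_j\perp\gamma_{j-1}$. Draw $n_j$ observations $\pm v_j$ with independent fair signs, and let $S_j$ be the sum of the signs. Set
$$\gamma_j=\gamma_{j-1}+\delta_j\operatorname{sign}(S_j)\,v_j,\qquad\operatorname{sign}(0):=0.$$
Since $\sum_j\delta_j\le1/(8d)$, all weights stay in the square $[\frac1{8d},\frac3{8d}]^2$.

Let $F_j(\gamma)$ be the sum of $\log(1+\gamma^\top X_i)$ over the first $j$ stages. It has at most $4n_j/3$ terms. On the square, $|\gamma^\top X_i|\le1/2$, so each term has second derivative at least $-4$ in every unit direction.

At $\gamma_{j-1}$, the terms of stage $j$ vanish, and their derivatives along $v_j$ sum to $S_j$. Taylor's theorem gives
$$F_j(\gamma_j)\ge F_{j-1}(\gamma_{j-1})+\delta_j\operatorname{sign}(S_j)\,v_j^\top\nabla F_{j-1}(\gamma_{j-1})+\delta_j|S_j|-\tfrac83\delta_j^2n_j.$$
The second term has mean zero. Hölder's inequality and $\mathbb ES_j^4\le3n_j^2$ give $\mathbb E|S_j|\ge\sqrt{n_j/3}$. So each stage increases $\mathbb EF_j(\gamma_j)$ by at least
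$$\frac1{8\sqrt3}-\frac1{24}>\frac1{40}.$$

*Step 3: all coordinates.* Repeat this construction on $\lfloor d/2\rfloor$ disjoint pairs. This uses at most $d^34^J\le n$ observations, and we set the remaining ones to zero.

The final weights sum to less than one, so they define a portfolio, with the remaining weight on the constant e-value. Each observation involves only one pair, so the log-wealths of the pairs add. Hence $\mathbb EK_n\ge\lfloor d/2\rfloor J/40$. ∎

### A.4 Proof of Theorem 4.1

Write $\ell=\ell_Q^\star$ and $\xi_i=\log(\lambda_Q^\top\mathbf E_i)$. Since $K_n\ge\sum_{i\le n}\xi_i$, inequality (12) and the strong law give $\liminf n^{-1}\log W_n\ge(1-\varepsilon)\ell$ for every $\varepsilon$. The matching upper bound holds for every e-process, as recalled in Section 1.1.

Put $n_0=1+2/(\varepsilon\ell)$. The derivative of $\log w(\nu)$ lies between $0$ and $2/\nu$. So, for all $n\ge1$,
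$$\log w(n)\le\log w(n_0)+2n/n_0\le\log w(n_0)+\varepsilon\ell n.$$
By (12), $\tau_\alpha$ is at most the first time $N$ at which the random walk with increments $\eta_i=(1-\varepsilon)\xi_i-\varepsilon\ell$ exceeds
$$b:=\log(1/\alpha)+c_d(\varepsilon)+\log w(n_0).$$
For i.i.d. increments with mean $\mu>0$, Lorden (1970) bounds the expected excess over any level $b\ge0$ by $\mathbb E[(\eta_1^+)^2]/\mu$. Together with Wald's identity, this gives
$$\mu\,\mathbb EN\le b+\mathbb E[(\eta_1^+)^2]/\mu.$$
Here $\mu=(1-2\varepsilon)\ell$ and $\eta_1^+\le\xi_1^+$, which proves the stated bound.

Finally, (3) applied to the constant e-value gives $\mathbb E_Qe^{-\xi_1}\le1$. Hence $\ell\ge\mathbb E_Q[\xi_1-1+e^{-\xi_1}]$. The function $x-1+e^{-x}$ is nonnegative everywhere. For $x\ge0$ it is at least $x^2/(2+x)$, because $e^{-x}\ge(2-x)/(2+x)$. If $\xi_1\le\log B$, it follows that $\kappa_Q\le2+\log B$. ∎

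### A.5 Proof of Proposition 5.2

Let $\Psi(v)=v^2$ for $|v|\le1$, and $\Psi(v)=2|v|-1$ otherwise. This function is even and convex, and $\Psi(2v)\le4\Psi(v)$. For $v\ge-1$, the quantity $(1+\sqrt{1+v})^2$ lies between $\max(1,v)$ and $6\max(1,v)$. Therefore
$$\Psi(v)/12\le(\sqrt{1+v}-1)^2\le\Psi(v).\tag{14}$$

Let $\mathcal V\subset L^1(P)$ be the span of $\{z-1:z\in\mathcal Z\}$. If $\mathcal V=\{0\}$, there is nothing to prove. Otherwise, since $2|v|-1\le\Psi(v)\le2|v|$, the set
$$\{v\in\mathcal V:\ \mathbb E_P\Psi(v)\le y/4\}$$
is the unit ball of a norm $\|\cdot\|$ on $\mathcal V$. Take a $1/2$-net $\mathcal N$ of the dual unit sphere with at most $5^d$ elements. It satisfies $\max_{f\in\mathcal N}f(v)\ge\|v\|/2$ for all $v\in\mathcal V$.

If $h(z)>y$, then (14) gives $\mathbb E_P\Psi((z-1)/2)>y/4$, so $\|z-1\|>2$. Hence $z$ belongs to one of the convex sets
$$\mathcal Z_f:=\{z\in\mathcal Z:\ f(z-1)>1\},\qquad f\in\mathcal N.$$
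Every $z\in\mathcal Z_f$ has $\|z-1\|>1$, so $h(z)>y/48$ by (14). For such $z$,
$$\mathbb E_P\sqrt z=\tfrac12\big(1+\mathbb E_Pz-h(z)\big)\le e^{-y/96}.$$
Thus $Z_i(z)=e^{y/96}\sqrt{z(X_i)}$ is a concave e-family of dimension $d$ on each nonempty $\mathcal Z_f$. By (5) with $t=1/2$,
$$\mathbb E\Big[\sup_{z\in\mathcal Z_f}\prod_{i=1}^nz(X_i)^{1/4}\Big]\le2^de^{-ny/192}.$$
Markov's inequality and a union bound over $\mathcal N$ complete the proof. ∎

### A.6 Proof of Corollary 5.3

All constants below depend only on $p$ and $\Gamma$. Choose $L=O(\sqrt{\log n})$ so that $\mathbb P(|X_1|>L)\le n^{-2}$ and $\int_{|x|>L}\varphi\le1/n$. The event $\mathcal A=\{\max_i|X_i|\le L\}$ has probability at least $1-1/n$.

On $\mathcal A$, the distribution $\widehat G$ is supported in the ball of radius $L$. Otherwise, projecting its mass onto that ball would strictly increase the likelihood.

Let $k=\lceil2e^2L^2+\log n\rceil$, and let $T$ be the Taylor polynomial of the exponential of degree $k-1$. For $|v|\le2L^2$,
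$$|T(v)e^{-v}-1|\le e^{4L^2}\Big(\frac{2eL^2}k\Big)^k\le e^{4L^2-k}\le\frac1n.$$
For $G'$ supported in the ball of radius $L$, define
$$g_{G'}(x):=\frac n{n+1}\,\mathbf 1\{|x|\le2L\}\,\varphi(x)\int T(\theta^\top x)\,e^{-|\theta|^2/2}\,dG'(\theta).$$
Then $0\le g_{G'}\le f_{G'}$ everywhere, and $g_{G'}\ge\frac{n-1}{n+1}f_{G'}$ on $\{|x|\le2L\}$. Since $f_{G'}$ puts mass at most $1/n$ outside this set,
$$\int\big(\sqrt{f_{G'}}-\sqrt{g_{G'}}\big)^2\le\int(f_{G'}-g_{G'})\le\frac3n.\tag{15}$$

The set $\mathcal Z=\{g_{G'}/f_G\}$ is convex, and its elements are polynomials of degree less than $k$ multiplied by one fixed function. It therefore satisfies the hypotheses of Proposition 5.2 with $d=k^p+1=O((\log n)^p)$.

On $\mathcal A$, put $\hat z=g_{\widehat G}/f_G$. The likelihood of $\widehat G$ is at least that of $G$, so
$$\sum_i\log\hat z(X_i)\ge n\log\frac{n-1}{n+1}\ge-3.$$
Integrating the tail bound of Proposition 5.2 with $a=3$ gives $\mathbb E[h(\hat z)\mathbf 1_{\mathcal A}]=O(d/n)$.

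By (15) and the triangle inequality, the squared Hellinger distance between $f_{\widehat G}$ and $f_G$ is at most $2h(\hat z)+6/n$ on $\mathcal A$. It is at most $2$ on the complement of $\mathcal A$, which has probability at most $1/n$. This proves the corollary. ∎
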